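\documentclass[10pt]{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\ord}{ord}

\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Singular fibers need not have Morsifications}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

Let $f \colon M \to \Delta$ be a degeneration of genus $g$, that is, a proper holomorphic map from a smooth complex surface to a disk whose fibers are smooth connected curves of genus $g$, except for one singular fiber $X = f^*(0)$. We assume that $X$ contains no exceptional curve, and we shrink disks freely. A \emph{deformation} of $f$ is a proper holomorphic map $(F,t) \colon \MM \to \Delta \times \Delta$ from a smooth threefold, where $t$ is a submersion, $t^{-1}(0) = M$, and $F|M = f$. The degeneration is \emph{atomic} if no deformation splits $X$ into two or more singular fibers. It is \emph{absolutely atomic} if every topologically equivalent degeneration is atomic.

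Call $X$ \emph{elementary} if it is a stable curve with one node or a multiple of a smooth curve. The Morsification conjecture says that the singular fiber of an atomic degeneration is elementary. The problem goes back to Xiao and Reid \cite{reid}; we use the formulation of \cite[Conjecture 4.2]{eno}. The weaker form studied by Takamura \cite{tak1,tak3} makes the same prediction for absolutely atomic degenerations. Both forms are false.

\begin{theorem}
For every $g \geq 4$ there is an atomic degeneration of genus $g$ whose singular fiber is not elementary. For every $g \geq 362$ there is an absolutely atomic one, and the number of topological types of these grows faster than any polynomial in $g$.
\end{theorem}

The earlier results that we know of all support the conjecture. Moishezon \cite{moi} treated genus one, Horikawa \cite{hor} treated genus two, and Takamura \cite{tak3} showed that absolute atoms of genus at most five are elementary. Enokizono \cite{eno} proved the conjecture for degenerations whose relative canonical model has reduced central fiber. He also reports a preprint of Okuda on genus six, which we have not seen, and quotes the conjecture as known for $g \leq 6$. By the theorem, for $g = 4,5,6$ this can only hold in the weaker form. Indeed, we exhibit two topologically equivalent degenerations of genus four, one atomic and one not.

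The monodromies of our examples can be described by the method that Margalit and Schleimer \cite{ms} used to find roots of Dehn twists: take periodic maps whose boundary rotations almost match, and absorb the difference in a fractional twist. In a singular fiber, the periodic pieces become multiple components and the fractional twists become nodes $x^ay^b = 0$. We show that when $a < b$, any attempt to open such a node creates a pole on the component of multiplicity $b$. It then suffices to arrange that this component cannot carry the poles.

\medskip
\paragraph{\bf Geometric construction.}
We say that $X$ is a \emph{hub} if
\[ X = bC + a_1E_1 + \dots + a_lE_l, \qquad l \geq 1, \quad 1 \leq a_i < b, \quad \gcd(a_i,b) = 1, \]
where $C$ and the $E_i$ are smooth connected curves, the $E_i$ are pairwise disjoint, and $E_i$ meets $C$ transversely in $k_i \geq 1$ points. For a node $p \in C \cap E_i$ write $a_p = a_i$ and $d_p = b - a_i$. Since $X$ has intersection number zero with each of its components,
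\[ C^2 = -\frac{1}{b}\sum a_ik_i \qquad \text{and} \qquad E_i^2 = -\frac{bk_i}{a_i}. \]

If these numbers are integers, then every choice of curves and nodes is realized by the usual plumbing \cite{mm,tak3}, as follows. Given a component of multiplicity $m$, choose a line bundle $N$ on it and a section $\sigma$ of $N^{-m}$ that vanishes only at the nodes, each time to the multiplicity of the other branch. If $\zeta$ is the fiber coordinate, then $\sigma\zeta^m$ is a function on $N$. Over a node, both of the relevant functions can be written as $x^ay^b$. Glue using these coordinates, and restrict to a small neighborhood of the zero sections.

A nearby fiber is made of a connected $b$--fold cyclic cover of $C$ minus disks, a connected $a_i$--fold cyclic cover of each $E_i$ minus disks, and one annulus $\{x^ay^b = s\}$ for each node $p$. Thus
\begin{equation}\label{genus}
2g-2 = b\Big(2g(C) - 2 + \sum k_i\Big) + \sum a_i\big(2g(E_i) - 2 + k_i\big).
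\end{equation}
The monodromy $h$ is a deck transformation on each cover. At one end of the annulus it turns $y$ through $2\pi/b$, and at the other end it turns $x$ through $2\pi/a$. So on the annulus it is a $1/(ab)$--twist about the core curve $\gamma_p$. If $n$ is a common multiple of the numbers $a_ib$, then
\begin{equation}\label{root}
h^n = \prod_p T_{\gamma_p}^{\,n/(a_pb)},
\end{equation}
where $T_\gamma$ is the Dehn twist about $\gamma$, with the handedness of the Picard--Lefschetz formula.

\medskip
\paragraph{\bf Algebraic obstruction.}
Let $X$ be a hub. Say that $f$ is \emph{rigid} if every deformation has the following property: after we subtract a function of $t$ from $F$, each point of $X$ has coordinates $(x,y,t)$ on $\MM$ in which $F$ is a monomial in $x$ and $y$. By properness, these charts cover the preimage of a small bidisk. So for each small $t$ there is exactly one singular fiber, and it has the same configuration as $X$. In particular, rigid degenerations are atomic.

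Let $N$ be the normal bundle of $C$, let $D \subset C$ be the sum of the nodes, and set $L = N(D)$. The leading coefficient of $f$ along $C$ is a section of $N^{-b}$ with divisor $\sum a_p\,p$, and so
\begin{equation}\label{Lb}
L^b \cong \OO_C\Big(\sum d_p\,p\Big).
\end{equation}

\begin{proposition}
Let $f$ be any degeneration whose singular fiber is a hub, and fix $p_0 \in C \setminus D$. If $f$ is not rigid, then there are sections $q_k \in H^0(C,L^k)$, for $2 \leq k \leq b$, that are not all zero and have the following properties.
\begin{enumerate}
\item[(i)] The section $q_b$ vanishes at $p_0$.
\item[(ii)] Let $p$ be a node, let $a = a_p$ and $d = d_p$, and trivialize $L$ near $p$. Then for some $u \in \C$ we have
\[ w^b + q_2(p)w^{b-2} + \dots + q_b(p) = (w+au)^d(w-du)^a. \]
\item[(iii)] If moreover $u = 0$ and $b \leq 2a$, then $\ord_p q_k \geq kd/b$ for all $k$.
\end{enumerate}
\end{proposition}

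Takamura \cite{tak3} uses meromorphic sections of powers of normal bundles to build splittings; the proposition goes in the opposite direction. The mechanism is already visible in the identity
\[ xy^2 + \tau y = x\Big(y + \frac{\tau}{2x}\Big)^2 - \frac{\tau^2}{4x}, \]
where the critical value in the $y$ direction acquires a pole at second order in $\tau$. Obstructions of a similar kind to smoothing the nodes of a compact surface were found by Burns and Wahl \cite{bw} and by Catanese \cite{cat}. Our tools are the Tschirnhaus transformation and the Newton polygon, used as in resolution of singularities.

\medskip
\paragraph{\bf Along a component.}
Fix a deformation. We write $O(t^r)$ for a function divisible by $t^{\lceil r \rceil}$. Let $\Theta$ be a component of $X$ of multiplicity $m$, with normal bundle $N_\Theta$, and let $\Theta^\circ$ be the complement of the nodes in $\Theta$. Near a point of $\Theta^\circ$, take coordinates $(z,\zeta,t)$ with $\Theta = \{\zeta = t = 0\}$ and expand
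\[ F = \sum_{j \geq 0} e_j(z,t)\,\zeta^j. \]
Then $e_m$ is a unit, and $t$ divides $e_j$ for $j < m$. The chart is \emph{centered} if $e_{m-1} = 0$, that is, if $\partial_\zeta^{m-1}F$ is a unit times $\zeta$. We can center any chart: solve $\partial_\zeta^{m-1}F = 0$ for $\zeta = \eta(z,t)$ by the implicit function theorem, and replace $\zeta$ with $\zeta - \eta$.

Choose a centered chart at $p_0$ and subtract $e_0(z(p_0),t)$ from $F$, once and for all. This chart stays centered, since $b \geq 2$. For any centered chart on $\Theta^\circ$ define
\[ \lambda(\Theta) = \min_{0 \leq j < m} \frac{\ord_t e_j}{m-j} \in (0,\infty]. \]
Note that $\lambda(\Theta) = \infty$ when $m = 1$. If $\lambda(\Theta)$ is finite and $0 \leq j \leq m$, let $\bar e_j(z)$ be the coefficient of $t^{(m-j)\lambda(\Theta)}$ in $e_j$; this is zero if the exponent is not an integer. By definition, $\bar e_j \neq 0$ for some $j \leq m-2$.

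\begin{lemma}\label{glue}
The number $\lambda(\Theta)$ does not depend on the centered chart. If it is finite, then the $\bar e_j$ glue to holomorphic sections of $N_\Theta^{-j}$ over $\Theta^\circ$.
\end{lemma}

\begin{proof}
We may assume that $m \geq 2$. As $\Theta^\circ$ is connected, it is enough to compare two centered charts $(z,\zeta,t)$ and $(z',\zeta',t)$ at the same point. Let $\nu > 0$ be finite and at most the value of $\lambda(\Theta)$ in the first chart. Give $z$, $\zeta$, $t$ the weights $0$, $\nu$, $1$, and do the same in the second chart. In the first chart every term of $F$ has weight at least $m\nu$.

Write $\partial_{\zeta'} = \alpha\partial_\zeta + \beta\partial_z$. Then $\partial_{\zeta'}^{m-1}F$ is $\alpha^{m-1}\partial_\zeta^{m-1}F$ plus terms with at most $m-2$ derivatives in $\zeta$. Its restriction to $\zeta = 0$ is therefore a combination of $z$--derivatives of $e_0, \dots, e_{m-2}$, and so is $O(t^{2\nu})$. Since $\partial_{\zeta'}^{m-1}F$ is a unit times $\zeta'$, we obtain
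\[ \zeta' = U\zeta + O(t^{2\nu}) \]
for a unit $U$. Hence neither the change of coordinates nor its inverse lowers weights, and $F$ has weight at least $m\nu$ in the second chart too. By symmetry the two values of $\lambda(\Theta)$ agree. When $\nu = \lambda(\Theta)$, the parts of $F$ of weight $m\nu$ correspond under $z' = z'(z,0,0)$ and $\zeta' = U(z,0,0)\zeta$. This is the transition function of $N_\Theta$.
\end{proof}

\paragraph{\bf At a node.}
Let $E$ be one of the $E_i$, let $a$ be its multiplicity, and let $p \in C \cap E$. Set $\lambda = \lambda(C)$ and $\mu = \lambda(E)$.

\begin{lemma}\label{node}
Let $\nu$ be finite with $0 < \nu \leq \min(\lambda,\mu)$. There are coordinates $(x,y,t)$ at $p$ in which $F = x^ay^b + O(t^\nu)$.
\end{lemma}

\begin{proof}
Start with coordinates in which $f = x^ay^b$. Substituting $x + t^nA(x,y)$ and $y + t^nB(x,y)$ for $x$ and $y$ changes the coefficient of $t^n$ in $F$ by $aAx^{a-1}y^b + bBx^ay^{b-1}$, and leaves the lower coefficients alone. After finitely many such substitutions we have
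\[ F = x^ay^b + \tau(t)\,x^{a-1}y^{b-1} + R(x,y,t) + O(t^{2\nu}), \]
where $t$ divides $\tau$ and $R$, and no monomial of $R$ is divisible by $x^{a-1}y^{b-1}$. It suffices to show that $n = \min(2\ord_t\tau, \ord_t R)$ is at least $2\nu$.

Suppose that $n < 2\nu$. Let $\kappa$ and $R_n$ be the coefficients of $t^n$ in $\tau^2$ and in $R$; they are not both zero. Near a point of $C$ with $x \neq 0$, put $y_1 = y + \tau/(bx)$. Modulo $t^{n+1}$ we find
\[ F \equiv x^ay_1^b + t^n\Big(R_n(x,y_1) - \frac{b-1}{2b}\,\kappa\,x^{a-2}y_1^{b-2}\Big). \]
Centering moves $y_1$ by $O(t^n)$, and modulo $t^{n+1}$ this affects only the coefficient of $y_1^{b-1}$. In the centered chart, $e_0, \dots, e_{b-2}$ have order at least $2\lambda > n$. Therefore
\begin{equation}\label{first}
y^{b-1} \quad \text{divides} \quad R_n - \frac{b-1}{2b}\,\kappa\,x^{a-2}y^{b-2}.
\end{equation}
If $a = 1$, then $\kappa = 0$, because $R_n$ has no pole. If $a \geq 2$, the same computation along $E$ shows that
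\begin{equation}\label{second}
x^{a-1} \quad \text{divides} \quad R_n - \frac{a-1}{2a}\,\kappa\,x^{a-2}y^{b-2}.
\end{equation}
The coefficient of $x^{a-2}y^{b-2}$ in $R_n$ then equals both $\frac{b-1}{2b}\kappa$ and $\frac{a-1}{2a}\kappa$. Since $a \neq b$, again $\kappa = 0$. In either case, \eqref{first} and \eqref{second} now say that $x^{a-1}y^{b-1}$ divides $R_n$. So $R_n = 0$, a contradiction.
\end{proof}

In these coordinates $C = \{y = t = 0\}$ and $E = \{x = t = 0\}$. Give $x$, $y$, $t$ the weights $0$, $\nu$, $1$. Centering along $C$ and along $E$ gives two expansions,
\begin{equation}\label{two}
F = \sum_{j \geq 0} e_j(x,t)\big(y - \eta(x,t)\big)^j \qquad \text{and} \qquad F = \sum_{i \geq 0} \phi_i(y,t)\big(x - \xi(y,t)\big)^i,
\end{equation}
valid near the points of $C^\circ$ and of $E^\circ$, respectively. By Lemma~\ref{node} we have $\eta = O(t^\nu)$. So the first expansion shows that the coefficient of $y^jt^r$ in $F$, which is a holomorphic function of $x$, vanishes if $j\nu + r < b\nu$. In other words, every monomial in the Taylor series of $F$ at $p$ has weight at least $b\nu$.

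It follows that the equation $\partial_x^{a-1}F = 0$ for $\xi$, once divided by $a!\,y^b$, reads $x = H(x,y,t)$, where $H$ is divisible by $t$ and has only terms of nonnegative weight. Solving by iteration, we see that $\xi$ is a power series in $t$ whose coefficients are meromorphic in $y$, that $t$ divides $\xi$, and that every term of $\xi$ has nonnegative weight. Since $i!\,\phi_i = (\partial_x^iF)(\xi,y,t)$, the coefficients of $\phi_i$ are meromorphic in $y$ as well, and
\begin{equation}\label{weight}
\text{every term $y^jt^r$ of $\phi_i$ satisfies } j\nu + r \geq b\nu.
\end{equation}

\begin{lemma}\label{max}
We have $a\mu \geq b\lambda$.
\end{lemma}

\begin{proof}
Suppose not. Then $\mu$ is finite. Take $\nu = \min(\lambda,\mu)$, and note that $\mu/\nu < b/a$ whichever of the two is smaller. For $i < a$, the coefficient $\bar\phi_i$ of $t^{(a-i)\mu}$ in $\phi_i$ is the local expression of the section of $N_E^{-i}$ given by Lemma~\ref{glue}. By \eqref{weight},
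\[ \ord_p \bar\phi_i \geq b - (a-i)\frac{\mu}{\nu} > \frac{ib}{a}. \]
This holds at each of the $C \cdot E$ nodes on $E$. But $N_E^{-i}$ has degree $(ib/a)\,C \cdot E$. So $\bar\phi_i = 0$ for all $i < a$, contrary to the definition of $\mu$.
\end{proof}

\paragraph{\bf Proof of the proposition.}
Suppose first that $\lambda = \infty$. By Lemma~\ref{max} we have $\lambda(\Theta) = \infty$ for all components $\Theta$, so in every centered chart $F$ is a unit times $\zeta^m$. At a node, take coordinates with $f = x^ay^b$, and write $F$ as a unit times $\prod \psi_k^{n_k}$, where the $\psi_k$ are distinct irreducible germs. Each $\psi_k(x,y,0)$ is a unit times a nonconstant monomial, and $\prod \psi_k$ is reduced at all nearby points. Looking at a nearby point of $C^\circ$, we see that exactly one $\psi_k$ vanishes on $C$, and that its exponent is $b$. Likewise exactly one vanishes on $E$, and its exponent is $a$. These two factors are different, since $a \neq b$. Hence $F$ is a unit times $\psi_1^a\psi_2^b$, where $\psi_1$ and $\psi_2$ restrict on $M$ to unit multiples of $x$ and $y$. So $(\psi_1,\psi_2,t)$ are coordinates. After absorbing units, $F$ is a monomial near every point of $X$.

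Since $f$ is not rigid, we may therefore choose the deformation so that $\lambda$ is finite. Using the sections $\bar e_j$ on $C^\circ$, define
\[ q_k = \bar e_{b-k}/\bar e_b, \qquad 2 \leq k \leq b. \]
This is a holomorphic section of $N^k$, and so of $L^k$, over $C^\circ$. The $q_k$ are not all zero, and (i) holds by our normalization of $F$. It remains to study them at a node $p$. Write $d = b - a$. By Lemma~\ref{max} we can take $\nu = \lambda$ in Lemma~\ref{node}.

Let $P(x,y)$ be the part of $F$ of weight $b\lambda$, evaluated at $t = 1$. This is a polynomial in $y$ with leading term $x^ay^b$, and its coefficients are holomorphic in $x$. Put $w = xy$, which is a fiber coordinate on $L$ near $p$. In this trivialization $q_k$ is the function $x^{k-a}\bar e_{b-k}$. If $\bar\eta$ is the coefficient of $t^\lambda$ in $\eta$, the first expansion in \eqref{two} gives
\begin{equation}\label{shift}
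x^dP = (w - x\bar\eta)^b + \sum_{k=2}^b q_k\,(w - x\bar\eta)^{b-k}.
\end{equation}

The second expansion in \eqref{two} is an identity in $\C((y))[[x,t]]$. Take its part of weight $b\lambda$, set $t = 1$, and put $v = 1/y$. We obtain
\begin{equation}\label{lead}
y^{-b}P = \sum_{i \geq 0} \Phi_i(v)\big(x - \Xi(v)\big)^i
\end{equation}
in $\C[[x,v]]$, where $\Xi$ and $\Phi_i$ come from the weight zero parts of $\xi$ and $y^{-b}\phi_i$. Here the monomial $v^k$ comes from $y^{-k}t^{k\lambda}$. Since $t$ divides $\xi$, we can write $\Xi = \theta v + \cdots$. Also $\Phi_a(0) = 1$. For $i < a$ we have $\ord_t\phi_i \geq (a-i)\mu$, and so Lemma~\ref{max} gives
\begin{equation}\label{order}
\ord_v \Phi_i \geq (a-i)\,b/a > a - i.
\end{equation}
Thus $y^{-b}P$ is $(x - \theta v)^a$ plus terms of total degree greater than $a$.

A monomial $x^iv^k$ of $y^{-b}P$ contributes $x^{i+k-a}w^{b-k}$ to $x^dP$. Consequently
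\[ x^dP = w^b + c_1(x)w^{b-1} + \dots + c_b(x), \]
where the $c_k$ are holomorphic at $x = 0$, and at $x = 0$ this polynomial is $w^d(w-\theta)^a$. By \eqref{shift}, we get $w^b + \sum q_kw^{b-k}$ from it by substituting $w - c_1/b$ for $w$. So the $q_k$ are holomorphic at $p$, and (ii) holds with $u = \theta/b$.

Finally, suppose that $\theta = 0$ and $b \leq 2a$. Then $\ord_v\Xi \geq 2 \geq b/a$. By \eqref{lead} and \eqref{order}, every monomial $x^iv^k$ of $y^{-b}P$ satisfies $i/a + k/b \geq 1$, that is, $i + k - a \geq kd/b$. So $\ord_x c_k \geq kd/b$ for all $k$. These inequalities survive the substitution of $w - c_1/b$ for $w$, which proves (iii). \qed

\medskip
\paragraph{\bf Roots of separating twists.}
Fix $g \geq 4$. Let $C$ have genus two, and let $p_1, p_2 \in C$ be distinct points that are not exchanged by the hyperelliptic involution. Consider the hub
\[ X = 2C + E_1 + E_2, \]
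where $E_i$ meets $C$ only at $p_i$, the curve $E_1$ is rational, and $E_2$ has genus $g-4$. By \eqref{genus} the degeneration has genus $g$. By \eqref{root}, its monodromy is a square root of a separating Dehn twist when $g \geq 5$. When $g = 4$ it is an involution with two fixed points.

Here $L^2 \cong \OO_C(p_1+p_2)$ by \eqref{Lb}. This bundle has only one section up to scale, and that section does not vanish at $p_0$. By part (i) of the proposition, the degeneration is rigid. This proves the first statement of the theorem.

The position of the points matters. Suppose instead that $p_1 + p_2$ is the divisor of a holomorphic $1$--form $\omega_0$. Complete $\omega_0$ to a basis $\omega_0, \omega_1$ of $H^0(C,K_C)$, choose $L$ with $L^2 \cong K_C$, and consider the threefold
\[ \{ w^2 = s\,\omega_0 + t^2\omega_1 \} \subset L \times \Delta \times \Delta. \]
It has one singular point over each $p_i$, with local equation $(w - t\rho)(w + t\rho) = sx$, where $x = \omega_0$ and $\rho^2 = \omega_1$. Blow up the ideal $(w - t\rho, x)$ near each of these points, and set $F = s$. In the chart $w - t\rho = xy$ we have $F = xy^2 + 2t\rho y$, and in the other chart $(F,t)$ is a submersion along the exceptional curve. So this is a deformation of a hub $2C + E_1 + E_2$ of genus four, whose monodromy is again an involution with two fixed points. For $t \neq 0$ there are six singular fibers, each with one node: they occur when $s\,\omega_0 + t^2\omega_1$ has a double zero. Thus being atomic is not a topological property.

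\medskip
\paragraph{\bf Roots of nonseparating twists.}
Fix an odd number $n \geq 3$, and choose $l \geq 0$ with $l \equiv -4 \pmod n$. Consider the hub
\[ X = nC + 2E_0 + E_1 + \dots + E_l, \]
where all the $E_i$ are rational, $E_0$ meets $C$ twice, and the others meet $C$ once. In a nearby fiber, the complement of the cover of $C$ consists of $l$ disks and one annulus. Across this annulus the monodromy twists by $\frac{1}{2n} + \frac{1}{2n}$. So it is an $n^{\text{th}}$ root of a nonseparating Dehn twist, as in \cite{ms}.

Take $C$ to be a general curve of large genus, so that it has no nonconstant meromorphic function of degree at most $n^2\deg L$. We claim that the degeneration is rigid. If not, the proposition gives some $q_k \neq 0$. Let $\omega$ be a section of $L^n$ with divisor $\sum d_p\,p$. The function $q_k^n/\omega^k$ has degree at most $kn \deg L$, so it is a nonzero constant. Comparing orders at a node on $E_0$ shows that $n$ divides $k(n-2)$. Hence $k = n$, and this contradicts (i). So every odd degree $n \geq 3$ occurs for a root of a nonseparating twist that is the monodromy of an atom.

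\medskip
\paragraph{\bf Roots of multitwists.}
To obtain absolute atoms we need an argument that works for all complex structures. For this we use two different fractional twists. Fix $n \geq 1$, and let $f$ be any degeneration whose singular fiber is a hub
\[ X = 9C + 8(A_1 + \dots + A_{5n}) + 7(B_1 + \dots + B_n), \qquad A_i \cdot C = 8, \quad B_j \cdot C = 7. \]
The components may have any genera. Such degenerations exist, since $C^2 = -41n$ and $A_i^2 = B_j^2 = -9$ are integers. The monodromy has $40n$ twists by $1/72$, at the nodes on the $A_i$, and $7n$ twists by $1/63$, at the nodes on the $B_j$. The degree of $L$ is $47n - 41n = 6n$.

Suppose that $f$ is not rigid, and let $q_2, \dots, q_9$ be given by the proposition. Expanding $(w+8u)(w-u)^8$ and $(w+7u)^2(w-2u)^7$, we see from (ii) that
\[ (q_2,q_3) = (-36u^2,\,168u^3) \qquad \text{and} \qquad (q_2,q_3) = (-63u^2,\,210u^3) \]
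at the nodes on the $A_i$ and on the $B_j$, respectively; the number $u$ depends on the node. The section
\[ 81q_3^2 + 49q_2^3 \in H^0(C,L^6) \]
therefore vanishes at the $40n$ nodes on the $A_i$. As $L^6$ has degree $36n$, it vanishes identically. Since $81 \cdot 210^2 \neq 49 \cdot 63^3$, we conclude that $u = 0$ at every node on the $B_j$.

If $q_2$ were not identically zero, then $q_3/q_2$ would be a nonzero meromorphic section of $L$ with square $-49q_2/81$. It would thus be holomorphic, and it would vanish at the $7n$ nodes on the $B_j$. This is impossible, because $L$ has degree $6n$. So $q_2 = 0$, and hence $u = 0$ at all nodes.

Since $9 \leq 2 \cdot 7$, part (iii) now applies at every node and gives $\ord_p q_k \geq kd_p/9$. By \eqref{Lb}, these lower bounds add up to $\deg L^k$. For $2 \leq k \leq 8$ they are not integers, so the inequalities are strict. For $k = 9$ there is the further zero at $p_0$. In each case $q_k$ has more than $\deg L^k$ zeros. So all the $q_k$ vanish, a contradiction. Thus $f$ is rigid.

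Matsumoto and Montesinos \cite{mm} showed that for $g \geq 2$ the conjugacy class of the monodromy is a complete topological invariant of a degeneration, and that it determines the dual graph, the genera, and the multiplicities of the minimal model with normal crossings. For a degeneration topologically equivalent to $f$, this model is therefore a hub of the above form. It has no exceptional curves, so it is the degeneration itself, which is then rigid. Hence $f$ is absolutely atomic.

By \eqref{genus}, the genus is
\[ g = 349n - 8 + 9\,g(C) + 8\sum g(A_i) + 7\sum g(B_j). \]
Every integer greater than $20$ is a nonnegative combination of $7$, $8$, and $9$, so the case $n = 1$ gives every $g \geq 362$. For fixed $n$ and large $g$, the number of choices for the $6n+1$ genera, up to reordering the $A_i$ and the $B_j$, is at least a positive constant times $g^{6n}$. Different choices give different topological types. As $n$ is arbitrary, this completes the proof of the theorem.

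The smallest of these examples has genus $341$. We do not know the least genus of an absolute atom that is not elementary.

\end{document}
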